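\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Car}{\mathcal C}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\sspoly}{\mathrm{ss}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}

\title[Unlikely Newton polygons in every characteristic]{Unlikely Newton polygons and Ekedahl--Oort types in every characteristic via dihedral degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Newton polygon or an Ekedahl--Oort type in dimension $g$ is called unlikely if its stratum in $\mathcal A_g$ has codimension greater than $3g-3$. We prove that there is an absolute constant $g_0$ such that, for every $g\geq g_0$ and every prime $p$, an unlikely Newton polygon and an unlikely Ekedahl--Oort type occur for smooth curves of genus $g$ in characteristic $p$. The codimension can be taken to be at least $(4-o(1))g$, uniformly in $p$. In a given genus, the earlier constructions of unlikely Newton polygons require either a bound or a congruence condition on $p$. Our curves are equivariant smoothings of nodal curves made of supersingular elliptic curves and ordinary hyperelliptic curves.
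\end{abstract}

\keywords{Newton polygons, Ekedahl--Oort types, Torelli locus, Cartier operator, unlikely intersections}
\subjclass[2020]{11G20, 14H10, 14H40, 14L05}
\maketitle

\section{Introduction}\label{Sec:1}

The Newton polygon and the Ekedahl--Oort type are two basic invariants of a principally polarized abelian variety in characteristic $p$. The first records its $p$-divisible group up to isogeny, and the second records its $p$-torsion up to isomorphism. Each defines a stratification of the moduli space $\mathcal A_g$ over $\Fp$, and the dimensions of all strata were determined by Oort~\cite{Oor01a,Oor01b}. It is not known in general which strata contain Jacobians of smooth curves.

The moduli space $\mathcal M_g$ has dimension $3g-3$, so a dimension count suggests that strata of larger codimension contain no such Jacobian. Oort~\cite{Oor05} asked how far this count can be trusted. Following~\cite{LMPT22,Sch26}, we call a Newton polygon or an Ekedahl--Oort type \emph{unlikely} if its stratum has codimension greater than $3g-3$. Unlikely Newton polygons exist for every $g\geq9$.

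Some of them are known to occur. Van der Geer and van der Vlugt constructed supersingular Artin--Schreier curves of large genus~\cite{GV92}, and supersingular curves of every genus for $p=2$~\cite{GV95}. Li, Mantovan, Pries and Tang~\cite{LMPT22} obtained infinite systems of unlikely polygons from cyclic covers of the line, under congruence conditions on $p$. Booher and Pries~\cite{BP25} and Schmidt~\cite{Sch26} studied abelian covers of the line branched at three points. Schmidt computed that, for $9\leq g\leq50$, these covers give unlikely polygons and types for a large proportion of primes. He conjectured that for $g\geq18$ they do so for every $p\not\equiv1\pmod M$, where $M$ is the least common multiple of the exponents of the Galois groups that occur in genus $g$.

In a fixed genus, each of these sources misses a set of primes of positive density. Artin--Schreier curves of genus $g$ exist only for $p\leq2g+1$, and Schmidt's covers are all ordinary when $p\equiv1\pmod M$. The known existence results that hold in a fixed genus for all $p$, such as those of~\cite{FG04,KHS20,Pri25}, concern strata that are not unlikely. This leaves the question whether, in a given genus, the dimension count fails in \emph{every} characteristic. As far as we know, for Newton polygons this was not known in any genus.

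Our first main result answers the question for all large $g$.

\begin{theorem}\label{the:main}
For every $\varepsilon>0$ there is an integer $g_0(\varepsilon)$ with the following property. For every $g\geq g_0(\varepsilon)$ and every prime $p$, there are smooth projective connected curves $C_1$ and $C_2$ of genus $g$ over $\Fp$ such that the Newton stratum of $C_1$ and the Ekedahl--Oort stratum of $C_2$ both have codimension at least $(4-\varepsilon)g$ in $\mathcal A_g$.
\end{theorem}

\begin{cor}\label{cor:main}
There is an absolute constant $g_0$ such that, in every genus $g\geq g_0$ and every positive characteristic, some smooth curve has an unlikely Newton polygon and some smooth curve has an unlikely Ekedahl--Oort type.
\end{cor}

\begin{remark}
For large $g$, Corollary~\ref{cor:main} gives the existence of unlikely polygons and types predicted by Schmidt's conjecture, and it includes the primes $p\equiv1\pmod M$. It does not prove that conjecture as stated, because we do not use three-point abelian covers. We have not computed $g_0$.
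\end{remark}

Outside a finite set of primes that does not depend on $g$, we can name the strata. Write $\sspoly^N\oplus\ord^{g-N}$ for the polygon with slope $1/2$ of multiplicity $2N$ and with slopes $0$ and $1$ of multiplicity $g-N$ each.

\begin{theorem}\label{the:precise}
For every $\varepsilon>0$ there are integers $p_1(\varepsilon)$ and $g_1(\varepsilon)$ such that the following hold for all $p>p_1(\varepsilon)$ and all $g\geq g_1(\varepsilon)$.
\begin{itemize}
\item[\rm (1)] Some smooth curve of genus $g$ over $\Fp$ has Newton polygon $\sspoly^N\oplus\ord^{g-N}$, with $N^2/4\geq(4-\varepsilon)g$.
\item[\rm (2)] Some smooth curve of genus $g$ over $\Fp$ has $a$-number $N$ and $p$-rank $g-N$, with $N^2/2\geq(4-\varepsilon)g$.
\end{itemize}
\end{theorem}

\begin{remark}
The constant $4$ has the following origin. Let a group of order $q$ act on a curve of genus $g$, and suppose that most of the genus comes from the fixed points of involutions. The curve with its action has about $4g/q$ moduli. Keeping a supersingular factor of dimension $N$, on which the group acts by a multiple of the regular representation, imposes about $N^2/(4q)$ conditions. The two numbers agree when $N^2/4=4g$. The proof shows that almost all of these moduli can be used while the curve stays smooth.
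\end{remark}

We start from a nodal curve with many supersingular elliptic components and smooth it. The use of the boundary of $\mathcal M_g$ for such problems goes back to Faber and van der Geer~\cite{FG04}; see also~\cite{GP05,LMPT22,Pri25}. Our expansion of the Cartier matrix is an analogue of Fay's expansion of the period matrix~\cite[Chapter~III]{Fay73}, and Lemma~\ref{lem:rauch} is an analogue of Rauch's variational formula~\cite{Rau59}. The use of coordinate subspaces in a display to control Newton polygons follows Oort~\cite{Oor00}.

The paper is organized as follows. Section~\ref{Sec:2} describes a linear space of supersingular deformations. Section~\ref{Sec:3} studies exact differentials on hyperelliptic curves. Section~\ref{Sec:4} computes the leading term of the Cartier matrix of a smoothing, and Section~\ref{Sec:5} constructs the nodal curves. Section~\ref{Sec:6} proves the theorems, and Section~\ref{Sec:7} gives two examples. Throughout, $k=\Fp$. In Sections~\ref{Sec:2}--\ref{Sec:5} the prime $p$ is odd.

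\section{Supersingular deformations}\label{Sec:2}

\subsection{Basics}
We use the following consequences of Oort's dimension formulas.

\begin{lemma}[\cite{Oor01a,Oor01b}]\label{lem:codim}
A Newton stratum of $\mathcal A_g$ on which the slope $1/2$ has multiplicity at least $2N$ has codimension at least $\lfloor(N+1)^2/4\rfloor$. An Ekedahl--Oort stratum on which the $a$-number is at least $N$ has codimension at least $N(N+1)/2$.
\end{lemma}

Let $X$ be a formal $p$-divisible group over a complete local $k$-algebra, and let $\omega_X$ be its module of invariant differentials. Verschiebung induces a linear map $\Car:\omega_X\to\omega_X^{(p)}$. The \emph{Cartier matrix} $T$ of $X$ in a basis $(\omega_u)$ is defined by
\[
 \Car(\omega_u)=\sum_vT_{uv}\,\omega_v^{(p)}.
\]
A change of basis replaces $T$ by $UT(U^{(p)})^{-1}$.

\begin{lemma}[\cite{Nor75}; see also \cite{Oor00,Zin02}]\label{lem:norman}
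Let $X_0$ be a principally quasi-polarized formal $p$-divisible group over $k$. Let $(x,y)$ be a symplectic basis of its covariant Dieudonn\'e module, with the vectors $y$ in the image of $V$, and write
\[
 (Fx,V^{-1}y)=(x,y)\begin{pmatrix}M_1&M_2\\M_3&M_4\end{pmatrix}.
\]
The universal polarized deformation of $X_0$ in characteristic $p$ is defined over $k[[Z]]$, where $Z$ is a symmetric matrix of variables. It has the display
\[
 \begin{pmatrix}M_1+[Z]M_3&M_2+[Z]M_4\\M_3&M_4\end{pmatrix},
\]
where $[Z]$ is the entrywise Teichm\"uller lift. The matrix $M_1+ZM_3$ describes the map on Lie algebras dual to $\Car$.
\end{lemma}

\subsection{A linear space of supersingular deformations}
Fix a supersingular elliptic curve $E$ over $k$. Its Dieudonn\'e module has a basis $e,Fe$ with $F^2e=-pe$. We may assume that $\langle e,Fe\rangle=1$, since scaling a quasi-polarization by $\mathbb Z_p^\times$ does not change its deformations. Let $\theta$ be the invariant differential of $E$ dual to $e$.

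Let $G$ be a finite group, let $n$ be even, and put $I=\{1,\ldots,n\}$. Put
\[
 X_0=E[p^\infty]^{I\times G},
\]
with the product quasi-polarization. The group $G$ permutes the factors by left multiplication. The space $\omega_{X_0}$ has the basis $\theta_{i,h}$, with $(i,h)\in I\times G$. Let $\mathcal T$ be the space of symmetric matrices over $k$ indexed by $I\times G$. We regard its elements also as bilinear forms on $\omega_{X_0}$.

\begin{prop}\label{prop:W}
The polarized deformation space of $X_0$ in characteristic $p$ can be identified $G$-equivariantly with the completion of $\mathcal T$ at $0$, in such a way that the following hold.
\begin{itemize}
\item[\rm (1)] The tautological matrix is the Cartier matrix of the universal deformation in a basis lifting $(\theta_{i,h})$.
\item[\rm (2)] There is $\beta\in k$ such that all geometric fibers of the universal deformation over the $G$-stable linear subspace
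\[
 \mathcal W=\{T:\ T(\theta_{i,h}+\beta\theta_{i+1,h},\,\theta_{j,h'})=0
 \text{ for all odd }i,\text{ all }j\geq i,\text{ and all }h,h'\}
\]
are supersingular.
\end{itemize}
\end{prop}

\begin{proof}
Let a bar denote Frobenius on $W(\mathbb F_{p^2})$. The standard hermitian plane over $W(\mathbb F_{p^2})$ has a hyperbolic basis. Fix one. Its two vectors are isotropic, so all their coordinates are units.

For $1\leq a\leq n/2$, let $x_{a,h},x_{n+1-a,h}$ be this basis of the span of $e_{2a-1,h}$ and $e_{2a,h}$. Write $x=Ae$, with $x$ and $e$ regarded as columns. Then $\bar AA^t=J$, where $J$ is the matrix of the permutation $(a,h)\mapsto(n+1-a,h)$.

Put $y_{a,h}=Fx_{n+1-a,h}$. Then $(x,y)$ is a symplectic basis, and $M_1=M_4=0$, $M_3=-M_2=J$. By Lemma~\ref{lem:norman}, the universal display is
\begin{equation}\label{eq:display}
 Fx=J[Z]x+Jy,\qquad V^{-1}y=-Jx.
\end{equation}
The group $G$ permutes this basis, so it acts on the deformation space by permuting the entries of $Z$. On the Lie algebra, in the basis $e=A^{-1}x$, we have
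\[
 Fe=\bar A^{-1}JZAe=A^tZAe.
\]
Hence the linear coordinates $T=A^tZA$ satisfy (1).

Let $(x^*_{a,h})$ be the basis of $\omega_{X_0}$ dual to $(x_{a,h})$. Then $Z$ is the Gram matrix of $T$ in this basis. For $a\leq n/2$, the vector $x^*_{n+1-a,h}$ lies in the span of $\theta_{2a-1,h}$ and $\theta_{2a,h}$ and kills $x_{a,h}$. It is therefore a multiple of $\theta_{2a-1,h}+\beta\theta_{2a,h}$, with $\beta$ independent of $a$ and $h$.

Suppose that $T\in\mathcal W$. Let $c\geq c'$ and $c+c'>n$, and write $c=n+1-a$. Then $a\leq c'\leq n+1-a$, so $x^*_{c',h'}$ is a combination of the $\theta_{j,h'}$ with $j\geq2a-1$. Thus $Z_{(c,h),(c',h')}=0$. By \eqref{eq:display}, for each $a\in I$ the span of the vectors $x_{c,h}$ and $y_{n+1-c,h}$ with $c\leq a$ is stable under $F$. Each graded piece of this filtration is the Dieudonn\'e module of $E[p^\infty]^G$. This proves (2).
\end{proof}

\section{Exact differentials on hyperelliptic curves}\label{Sec:3}

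\subsection{Basics}
We write $\Car$ also for the relative Cartier operator of a curve. It is linear over the base and takes values in differentials on the Frobenius twist. In a local coordinate $z$, with corresponding coordinate $z'$ on the twist,
\begin{equation}\label{eq:cartier}
 \Car\Bigl(\sum a_jz^j\frac{dz}z\Bigr)=\sum a_{pj}z'^j\frac{dz'}{z'}.
\end{equation}
Over a field, a rational differential is killed by $\Car$ if and only if it is exact.

Let $D$ be an ordinary curve, and let $P$ be a point with a local coordinate $z$. A differential whose only pole is at $P$, with principal part $dz/z^2$, has regular image under $\Car$. Since $\Car$ is bijective on regular differentials, exactly one such differential is killed by $\Car$. Call it $\eta_P$. The construction works in the same way in a family of ordinary curves.

\begin{definition}
For points $P,Q$ of $D$ with chosen local coordinates, $K(P,Q)$ is the constant term of the expansion of $\eta_P/dz_Q$ at $Q$. We allow $P=Q$.
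\end{definition}

\begin{lemma}\label{lem:sym}
We have $K(P,Q)=K(Q,P)$.
\end{lemma}

\begin{proof}
Assume that $P\neq Q$, and write $\eta_P=d\psi$. At each point $R$, let $\psi_R$ be the termwise primitive of the expansion of $\eta_P$. Then $\psi-\psi_R$ is a Laurent series in $z_R^p$. As $\eta_Q$ is exact, $(\psi-\psi_R)\eta_Q$ has no residue at $R$. The residue theorem gives
\[
 0=\sum_R\operatorname{Res}_R(\psi_R\eta_Q)=-K(Q,P)+K(P,Q).\qedhere
\]
\end{proof}

\subsection{Variation of the branch points}
Now let $D$ be the ordinary hyperelliptic curve
\[
 y^2=f(x)=\prod_{a=1}^{2\gamma+2}(x-w_a)
\]
of genus $\gamma$, with hyperelliptic involution $\iota$. At a finite non-Weierstrass point $P$ we always use the coordinate $x-x(P)$. The $\iota$-invariant part of $\eta_P$ is determined by its poles, so
\begin{equation}\label{eq:phi}
 \eta_P=\frac{dx}{2(x-x(P))^2}+\varphi_P(x)\frac{dx}y
\end{equation}
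for a rational function $\varphi_P$. In particular, if $x(P)\neq x(Q)$, then
\begin{equation}\label{eq:conj}
 K(P,Q)+K(P,\iota Q)=(x(P)-x(Q))^{-2}.
\end{equation}
We let the $w_a$ vary and keep the $x$-coordinates of the marked points fixed.

\begin{lemma}\label{lem:rauch}
If $x(P)\neq x(Q)$, then
\[
 \frac{\partial K(P,Q)}{\partial w_a}=\frac{2\varphi_P(w_a)\varphi_Q(w_a)}{f'(w_a)}.
\]
\end{lemma}

\begin{proof}
Work over a separable closure of $k(w_1,\ldots,w_{2\gamma+2})$. Extend $\partial=\partial/\partial w_a$ to the function field of $D$ by $\partial x=0$. It commutes with $d/dx$, so $\partial\eta_P$ is exact.

Let $W$ be the point over $w_a$. Every other point has a formal local coordinate killed by $\partial$, and the principal part of $\eta_P$ at $P$ is constant. Hence $\partial\eta_P$ is regular away from $W$. At $W$ take $z=\sqrt{x-w_a}$. Then
\[
 \partial(z^jdz)=\tfrac12(1-j)z^{j-2}dz.
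\]
It follows that $\partial\eta_P=\frac12K(P,W)\eta_W$. By Lemma~\ref{lem:sym},
\[
 \partial K(P,Q)=\tfrac12K(P,W)K(Q,W).
\]
Finally, \eqref{eq:phi} gives $K(P,W)=2\varphi_P(w_a)/\sqrt{f'(w_a)}$.
\end{proof}

\subsection{Independence of the values}
Let $b\geq2$ be even, and put
\begin{equation}\label{eq:params}
 \gamma=\frac{b(b+5)}2,\qquad \nu=2b^2.
\end{equation}
Split $\{1,\ldots,\nu\}$ into sets $B_1,\ldots,B_{2b}$ of size $b$. The next proposition shows that $b^2$ values of $K$ can be moved independently with only $b^2+5b+2$ branch points.

\begin{prop}\label{prop:gadget}
There is an integer $p_0(b)$ with the following property. For every $p>p_0(b)$ there is an ordinary hyperelliptic curve $D$ of genus $\gamma$ over $k$, with finite non-Weierstrass points $P_1,\ldots,P_b,Q_1,\ldots,Q_\nu$ having distinct $x$-coordinates, such that for each $\ell=1,\ldots,2b$ the $b^2$ functions
\[
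 K(P_i,Q_j),\qquad 1\leq i\leq b,\quad j\in B_\ell,
\]
of the branch points have linearly independent differentials at $D$.
\end{prop}

\begin{proof}
Give the marked points the $x$-coordinates $1,\ldots,b+\nu$. Let $\mathcal H$ be the smooth affine scheme over $\mathbb Z[1/(b+\nu)!]$ that parametrizes distinct $w_a$ avoiding these values, together with the $y$-coordinates of the marked points. The $w_a$ are \'etale coordinates on $\mathcal H$. The ordinary locus is dense in $\mathcal H_k$~\cite{GP05}. It is enough to prove, for a fixed $\ell$ and large $p$, that the required open condition holds on a dense subset of this locus. We first replace exactness by a condition that makes sense in characteristic $0$.

Let $\mathcal L\to\mathcal H$ be the bundle of Lagrangian complements to $H^0(D,\Omega^1)$ in $H^1_{\mathrm{dR}}(D)$. It is a torsor under the symmetric tensors in $H^0(D,\Omega^1)^{\otimes2}$, so it is affine. It is open in the bundle $\overline{\mathcal L}$ of all Lagrangian subspaces.

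For $L\in\mathcal L$ and a marked point $P$, there is a unique differential $\eta_P^L$ whose only pole is at $P$, with principal part $dz/z^2$, and whose de Rham class lies in $L$. Define $\varphi_P^L$ by \eqref{eq:phi}. Let $Y\subset\mathcal L$ be defined by the $b^2\times b^2$ minors of the matrix
\begin{equation}\label{eq:matrix}
 \bigl(\varphi_{P_i}^L(w_a)\,\varphi^L_{Q_j}(w_a)\bigr)_{(i,j),\,a},
 \qquad 1\leq i\leq b,\quad j\in B_\ell.
\end{equation}

\smallskip\noindent\emph{Step 1: $Y$ contains no complex fiber of $\mathcal L\to\mathcal H$.}
A symmetric tensor is given by a symmetric polynomial $S(x,x')$ of degree at most $\gamma-1$ in each variable. The image of $\eta_P^L$ in $H^1(D,\mathcal O)$ is Serre dual to evaluation at $P$. Translating $L$ by $S$ therefore adds $c_PS(x(P),x)$ to $\varphi_P^L$, with a constant $c_P\neq0$.

Let $\Pi$ be the monic polynomial whose roots are the $x$-coordinates of the $2b$ points in \eqref{eq:matrix}. Put $d=b/2$. Assign to the points $P_i$ the $b$ exponents
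\[
 0,\ldots,d-1,\qquad db,\ldots,db+d-1,
\]
and to the points $Q_j$ the $b$ exponents $0,d,\ldots,(b-1)d$. The $b^2$ sums of one exponent of each kind are distinct. For a point $P$ with exponent $\alpha$, put $U_P=\Pi x^\alpha$. By \eqref{eq:params}, $\deg U_P\leq\gamma-1$.

Let $\lambda_P$ be the Lagrange interpolation polynomials for the roots of $\Pi$, and set
\[
 S(x,x')=\sum_P\bigl(\lambda_P(x)U_P(x')+U_P(x)\lambda_P(x')\bigr).
\]
Then $S(x(P),x)=U_P(x)$. The products $U_{P_i}U_{Q_j}$ have distinct degrees, all less than $2\gamma+2$. Hence the matrix $(U_{P_i}(w_a)U_{Q_j}(w_a))$ has rank $b^2$. On the line $L+tS$, some minor of \eqref{eq:matrix} thus has a nonzero coefficient of $t^{2b^2}$.

\smallskip\noindent\emph{Step 2: the derivatives of the minors have no common complex zero.}
The Gauss--Manin connection lifts the $\partial/\partial w_a$ to commuting vector fields $\nabla_a$ on $\mathcal L$. Let $\mathfrak a$ be the ideal generated by the minors and all their iterated derivatives under the $\nabla_a$.

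Suppose that $\mathfrak a$ vanishes at $L\in\mathcal L(\mathbb C)$. Then the local horizontal section through $L$ lies in $Y$. All its analytic continuations lie in the Zariski closure of $Y_{\mathbb C}$ in $\overline{\mathcal L}_{\mathbb C}$. This closure therefore contains the monodromy orbit of $L$.

The monodromy group of the hyperelliptic family has finite index in $\mathrm{Sp}_{2\gamma}(\mathbb Z)$~\cite{ACa79}. This remains true on a Zariski open subset of the base and on a finite \'etale cover. Hence the orbit is Zariski dense in the Lagrangian Grassmannian. So $Y$ contains the whole fiber of $\mathcal L$ through $L$, contrary to Step 1.

\smallskip\noindent\emph{Step 3: reduction modulo $p$.}
By Step 2 and the Nullstellensatz, $\mathfrak a$ contains a positive integer. Let $p_0(b)$ be the larger of this integer and $b+\nu$, and let $p>p_0(b)$.

In characteristic $p$, the kernel of the Cartier map on $H^1_{\mathrm{dR}}$ is the conjugate filtration. It is Lagrangian, and it is stable under the Gauss--Manin connection~\cite{Kat70}. Over the ordinary locus it is complementary to $H^0(D,\Omega^1)$, so it defines a section $\rho$ of $\mathcal L$. We have
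\[
 \rho^*\circ\nabla_a=\frac{\partial}{\partial w_a}\circ\rho^*,
 \qquad \rho^*\varphi_P^L=\varphi_P.
\]
If the pullbacks of all the minors vanished on a nonempty open set, then $\rho^*\mathfrak a$ would vanish there. This is impossible, because $\mathfrak a$ contains an integer prime to $p$. Lemma~\ref{lem:rauch} completes the proof.
\end{proof}

\section{Cartier matrices of smoothings}\label{Sec:4}

\subsection{Basics}
Let $R_0=k[[\zeta]]$ be a power series ring in finitely many variables, and put $R=R_0[[s]]$. Let $C_0$ be a connected stable curve over $R_0$ obtained by gluing the following smooth curves along disjoint sections:
\begin{itemize}
\item constant copies $E_u$ of $E$, for $u\in I\times G$;
\item ordinary curves, which we call \emph{bridges};
\item possibly some projective lines.
\end{itemize}
Choose a formal coordinate on each branch of each node. On the $E_u$ we use constant points, and constant coordinates $z$ with $\theta=(1+O(z))dz$. Assume that every node $e$ is of one of the following three kinds, and assign to it a parameter $t_e\in R$:
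\begin{itemize}
\item[(i)] it joins some $E_u$ to a bridge, and $t_e=\tau_es$ with $\tau_e\in R_0^\times$;
\item[(ii)] it joins some $E_u$ to some $E_v$, possibly with $u=v$, and $t_e=\tau_es^2$ with $\tau_e\in R_0^\times$;
\item[(iii)] it lies on no bridge, and $t_e=s^3$.
\end{itemize}

Formal patching~\cite{HS99} gives a stable curve $C$ over $R$ with reduction $C_0$. Its $s$-adic completion is the trivial deformation away from the nodes. At a node $e$ with branch coordinates $z,\tilde z$, it is given by $z\tilde z=t_e$. The curve $C$ is smooth where $s\neq0$. Any automorphism of $C_0$ that respects the coordinates and the parameters extends to $C$.

At a node, the dualizing sheaf is generated by $dz/z=-d\tilde z/\tilde z$. If one of its sections has expansions $\sum a_jz^j\,dz/z$ and $\sum\tilde a_j\tilde z^j\,d\tilde z/\tilde z$ on the two branches, then
\begin{equation}\label{eq:match}
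 a_{-j}=-t_e^j\,\tilde a_j\qquad(j\geq0).
\end{equation}

We recall the structure of $\operatorname{Pic}^0_{C/R}$ from~\cite[Chapters~II and~III]{FC90}. Its $s$-adic completion is that of an extension of a principally polarized abelian scheme $\mathcal B$ by a torus. Modulo $s$, the scheme $\mathcal B$ is the product of the polarized Jacobians of the components. On a smooth fiber of $C$, the $p$-divisible group of the Jacobian has a filtration whose graded pieces are multiplicative, the fiber of $\mathcal B[p^\infty]$, and \'etale.

Over the complete local ring $R$, let $X$ be the connected part of $\mathcal B[p^\infty]$ modulo its multiplicative part. Since the bridges are ordinary, $X$ is a polarized deformation of $X_0$. On every smooth geometric fiber of $C$, the $p$-divisible group of the Jacobian differs from the fiber of $X$ only by multiplicative and \'etale factors.

The module $\omega_X$ is a direct summand of $H^0(C,\omega_{C/R})$, and the map $\Car$ on it is the restriction of the Cartier operator of $C$. Modulo $s$ it is spanned by the $\theta_u$. We choose a basis $(\omega_u)$ of $\omega_X$ with $\omega_u\equiv\theta_u\pmod s$.

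\subsection{The leading term}
For a node $e$ of kind (i), let $P_e$ be its point on the bridge. Define
\begin{equation}\label{eq:Lambda}
 \Lambda_{uv}=\sum_{(e,e')}\tau_e\tau_{e'}K(P_e,P_{e'})-\sum_e\tau_e\ \in R_0.
\end{equation}
The first sum is over pairs of nodes of kind (i) on the same bridge, with $e$ on $E_u$ and $e'$ on $E_v$. The second is over nodes of kind (ii) joining $E_u$ to $E_v$, counted twice if $u=v$. The matrix $\Lambda$ is symmetric by Lemma~\ref{lem:sym}.

\begin{prop}\label{prop:leading}
There is a constant $c\in k^\times$ such that the Cartier matrix of $X$ in the basis $(\omega_u)$ satisfies
\[
 T\equiv c\,s^2\Lambda\pmod{s^3}.
\]
\end{prop}

\begin{proof}
Since $E$ is supersingular, $T\equiv0\pmod s$. We examine the residues, then the bridges, and then the elliptic components.

Fix a branch of a node, and let $r_u\in sR$ be the residue of $\omega_u$ there. By \eqref{eq:cartier}, we have $r_u=\sum_vT_{uv}r_v^p$. Iterating this equation shows that all $r_u$ vanish.

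On a bridge, write $\omega_u\equiv s\eta\pmod{s^2}$. By \eqref{eq:match}, the differential $\eta$ has principal part $-\tau_e\,dz/z^2$ at each node $e$ joining the bridge to $E_u$, and it has no other pole. On the bridge every $\omega_v^{(p)}$ is divisible by $s^p$, so $\Car(\eta)=0$. Therefore
\begin{equation}\label{eq:bridge}
 \eta=-\sum_e\tau_e\,\eta_{P_e},
\end{equation}
where $e$ runs over those nodes.

Now consider $\omega_u$ on $E_v$ modulo $s^3$. We read off its principal parts from \eqref{eq:match}. At a node $e'$ of kind (i), equation \eqref{eq:bridge} gives the principal part
\[
 s^2\sum_e\tau_e\tau_{e'}K(P_e,P_{e'})\,\frac{dz}{z^2}.
\]
At a branch of a node $e$ of kind (ii), the principal part is $-s^2\tau_e\,dz/z^2$ if the other branch is on $E_u$, and it is zero otherwise. At a node of kind (iii) it is zero. Thus $\omega_u$ has only double poles without residues on $E_v$, and the sum of their coefficients is $s^2\Lambda_{uv}$.

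The Cartier map on $H^1_{\mathrm{dR}}(E)$ is nonzero and kills $\theta$. So a differential on $E$ with a single pole, of principal part $dz/z^2$, has image $c\,\theta^{(p)}$ with $c\neq0$. By translation, $c$ does not depend on the position of the pole. Hence, on $E_v$,
\[
 \Car(\omega_u)\equiv c\,s^2\Lambda_{uv}\,\theta^{(p)}\pmod{s^3}.
\]
On the other hand, $\sum_{v'}T_{uv'}\omega_{v'}^{(p)}\equiv T_{uv}\theta^{(p)}\pmod{s^{p+1}}$ on $E_v$. Comparing the two congruences proves the proposition.
\end{proof}

\section{Nodal curves with a dihedral action}\label{Sec:5}

Let $G$ be the dihedral group of order $q\geq4$. Let $b,\gamma,\nu$ be as in \eqref{eq:params}, and assume that $p>\max(q,p_0(b))$. Fix the pointed curve $D$ of Proposition~\ref{prop:gadget}.

Let $m\geq2$ and $n=m\nu$. Divide $I$ into consecutive \emph{blocks} $I_1,\ldots,I_m$ of size $\nu$. Fix $\kappa\in\{1,2\}$. Call an index $i\in I$ \emph{active} if $i$ is odd or if $\kappa=2$. Divide the active indices of each block into $\kappa b$ \emph{row sets} of size $b$. Put
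\[
 \mathcal W_1=\mathcal W,\qquad\mathcal W_2=0.
\]
The two values of $\kappa$ correspond to the two parts of Theorem~\ref{the:precise}.

\subsection{The construction}
The Cayley graph of $G$ for two generating involutions is a cycle. We can therefore list the elements of $G$ as $h_1,\ldots,h_q$ with $h_{r+1}=\sigma_rh_r$ for $1\leq r<q$, where each $\sigma_r$ is an involution. Put $H_r=\langle\sigma_r\rangle$ for $1\leq r<q$, and put $H_0=1$ and $h_0=1$. The elements
\begin{equation}\label{eq:basis}
 \delta_0=1,\qquad\delta_r=h_r-\sigma_rh_r\quad(1\leq r<q)
\end{equation}
form a basis of the group algebra $k[G]$.

We build $C_0$ from the curves $E_{i,h}$ in three steps. Nodes are always added in free $G$-orbits. They are placed at points of the $E_{i,h}$ not used before, with $G$-compatible coordinates and a common parameter for each orbit.

\smallskip\noindent\emph{Bridges.}
Put $B_0=\{1,\ldots,\nu\}$. Consider each quadruple $(A,I_\mu,r,\ell)$ in which $A$ is a row set, $I_\mu$ is a block after the one containing $A$, $0\leq r<q$, and $0\leq\ell\leq2b$. Index the points $P_i$ by $A$ and the points $Q_j$ by $I_\mu$, in increasing order. The sets $B_\ell$ then become subsets of $I_\mu$.

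For each quadruple take a copy $D'$ of $D$. If $\ell=0$, the copy is constant. If $\ell\geq1$, we deform its $2\gamma+2$ branch points by new variables of $R_0$. Let $\sigma_r$ act on $D'$ by $\iota$, and form $G\times^{H_r}D'$. This is a disjoint union of $[G:H_r]$ bridges. For every $h\in G$, make the following nodes of kind (i):
\[
 [h,P_i]\ \text{is joined to}\ E_{i,h}\quad(i\in A),\qquad
 [h,Q_j]\ \text{is joined to}\ E_{j,hh_r}\quad(j\in B_\ell).
\]
Put $\tau_e=-1$ at the points $[h,Q_j]$ when $\ell=0$, and put $\tau_e=1$ in all other cases.

\smallskip\noindent\emph{Direct nodes.}
For each pair $i\leq j$ in the same block and each $h'\in G$, add two orbits of nodes of kind (ii). Each orbit joins $E_{i,h}$ to $E_{j,hh'}$ for all $h\in G$. Its coefficient $\tau_e$ is the sum of a new variable of $R_0$ and a nonzero constant, which is chosen below.

\smallskip\noindent\emph{Padding.}
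We may perform each of the following two operations any number of times, using nodes of kind (iii). The first adds a node joining $E_{1,h}$ to itself for every $h$. It raises the genus by $q$. The second takes a projective line with a faithful action of $G$ and joins the points of a free orbit equivariantly to the curves $E_{1,h}$. It raises the genus by $q-1$. Neither operation changes $\Lambda$.

\smallskip
The curve $C_0$ is connected and stable, and $G$ acts on it. Hence $G$ acts on its smoothing $C$, and $\Lambda\in\mathcal T^G\otimes R_0$.

\subsection{Transversality}

\begin{prop}\label{prop:trans}
The nonzero constants can be chosen so that $\Lambda$ vanishes at $\zeta=0$. The differential of $\Lambda$ at $\zeta=0$ then maps onto $\mathcal T^G/\mathcal W_\kappa^G$.
\end{prop}

\begin{proof}
A matrix $T\in\mathcal T^G$ is determined by the elements
\[
 T[i,j]=\sum_{h\in G}T_{(i,1),(j,h)}\,h\in k[G].
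\]
Let $\mathcal T_0\subset\mathcal T^G$ consist of the matrices with $T[i,j]=0$ whenever $i$ and $j$ lie in different blocks.

Suppose that $i$ lies in an earlier block than $j$. By \eqref{eq:Lambda}, a quadruple $(A,I_\mu,r,\ell)$ contributes to $\Lambda[i,j]$ only if $i\in A$ and $j\in B_\ell\subset I_\mu$. For $\ell\geq1$ the contribution is
\begin{equation}\label{eq:contribution}
 \begin{cases}
 K(P_i,Q_j)\cdot1,&\text{if }r=0,\\
 K(P_i,Q_j)\,h_r+K(P_i,\iota Q_j)\,\sigma_rh_r,&\text{if }r\geq1,
 \end{cases}
\end{equation}
computed on the corresponding copy $D'$. For $\ell=0$ it is the negative of \eqref{eq:contribution}. At $\zeta=0$ all copies equal $D$, and $j$ lies in $B_0$ and in exactly one other $B_\ell$. The contributions therefore cancel, and $\Lambda(0)\in\mathcal T_0$.

An orbit of direct nodes contributes $-\tau_e$ times the sum of the $G$-translates of a symmetrized elementary matrix. As $p\nmid q$, these sums span $\mathcal T_0$. Each is available twice, and every element of $k$ is a sum of two nonzero elements. So the constants can be chosen with $\Lambda(0)=0$. Varying the same coefficients shows that the image of $d\Lambda$ contains $\mathcal T_0$.

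Next vary the copy $D'$ of one quadruple with $\ell\geq1$. Modulo $\mathcal T_0$, this changes only the $\Lambda[i,j]$ with $(i,j)\in A\times B_\ell$, and their transposes. By \eqref{eq:conj}, the differential of \eqref{eq:contribution} is $dK(P_i,Q_j)\,\delta_r$. By Proposition~\ref{prop:gadget}, these $b^2$ coefficients can be prescribed freely. The $\delta_r$ form the basis \eqref{eq:basis}. Hence the image of $d\Lambda$ contains every $T\in\mathcal T^G$ such that $T[i,j]=0$ whenever $i$ is inactive and lies in an earlier block than $j$.

For $\kappa=2$ this is all of $\mathcal T^G$. For $\kappa=1$, let $T\in\mathcal T^G$, and define $T'\in\mathcal T^G$ as follows. Within each block, $T'$ agrees with $T$. For $i$ odd and $j$ in a later block, put
\[
 T'[i,j]=T[i,j]+\beta\,T[i+1,j],\qquad T'[i+1,j]=0.
\]
Here $i$ and $i+1$ lie in the same block, because $\nu$ is even. Then $T'$ lies in the image of $d\Lambda$, and $T-T'\in\mathcal W$.
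\end{proof}

\subsection{The genus}

\begin{lemma}\label{lem:genus}
The padding can be chosen so that $C_0$ has any prescribed genus $g\geq\Gamma(m)$, where
\[
 \Gamma(m)=\frac{\kappa\,q(q+1)}4\Bigl(1+\frac{20}b\Bigr)b^4m^2
 +\bigl(q\nu+q^2\nu(\nu+1)\bigr)m+q^2.
\]
\end{lemma}

\begin{proof}
The genus is at most the sum of the genera of the components plus the number of nodes. Each block has $q\nu$ elliptic components and $q^2\nu(\nu+1)$ direct nodes.

There are $\kappa b\binom m2$ pairs $(A,I_\mu)$. Each gives $(2b+1)q(q+1)/2$ bridges of genus $\gamma$, and $q^2(6b^2+b)$ nodes. For $b\geq2$,
\[
 \frac{(2b+1)q(q+1)}2\,\gamma+q^2(6b^2+b)
 \leq\frac{q(q+1)}4(2b^3+35b^2+9b)
 \leq\frac{q(q+1)}2\Bigl(1+\frac{20}b\Bigr)b^3.
\]
So the genus before padding is at most $\Gamma(m)-q^2$. Every integer at least $q^2$ is a nonnegative integral combination of $q$ and $q-1$.
\end{proof}

\section{Proof of Theorems}\label{Sec:6}

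\subsection{Proof of Theorem~\ref{the:precise}}
Choose even integers $q\geq4$ and $b\geq2$ such that
\begin{equation}\label{eq:ratio}
 \frac{4q}{(q+1)(1+20/b)}>4-\varepsilon,
\end{equation}
and put $p_1(\varepsilon)=\max(q,p_0(b))$. Fix $\kappa\in\{1,2\}$. For large $g$, let $m$ be maximal with $\Gamma(m)\leq g$, and put $N=qn=2qb^2m$. As $g\to\infty$, the quotient $\kappa N^2/(4g)$ tends to the left side of \eqref{eq:ratio}. Hence
\[
 \kappa N^2/4\geq(4-\varepsilon)g
\]
for all $g\geq g_1(\varepsilon)$, where $g_1(\varepsilon)$ does not depend on $p$.

Let $p>p_1(\varepsilon)$. Take the curve $C_0$ of genus $g$ given by Proposition~\ref{prop:trans} and Lemma~\ref{lem:genus}. Let $C$ be its smoothing over $R=k[[\zeta,s]]$, and let $\mathfrak m$ be the maximal ideal of $R$.

The deformation $X$ of Section~\ref{Sec:4} has dimension $N$. It carries an action of $G$ that lifts the action on $X_0$. By Proposition~\ref{prop:W}, it is classified by a matrix $\Phi\in\mathcal T^G\otimes\mathfrak m$. This is the Cartier matrix of $X$ in a basis congruent to $(\omega_u)$ modulo $\mathfrak m$. Thus $\Phi=UT(U^{(p)})^{-1}$ with $U\equiv1\pmod{\mathfrak m}$. Since $\Lambda$ has entries in $\mathfrak m$, Proposition~\ref{prop:leading} gives
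\[
 \Phi=c\,s^2\Psi,\qquad \Psi\in\mathcal T^G\otimes R,\qquad
 \Psi\equiv\Lambda\pmod{(s)+\mathfrak m^2}.
\]

Consider the equations that express the vanishing of $\Psi$ in $\mathcal T^G/\mathcal W_\kappa^G$. By Proposition~\ref{prop:trans}, they hold at $(\zeta,s)=(0,0)$, and their differentials with respect to $\zeta$ are independent there. Hensel's lemma gives a solution $\zeta=\zeta(s)$ over $k[[s]]$ with $\zeta(0)=0$.

Along this solution every $t_e$ is nonzero. So the generic fiber of $C$ is a smooth curve of genus $g$ over $k((s))$. If $\kappa=1$, then $\Phi$ takes values in $\mathcal W$, and $X$ is supersingular by Proposition~\ref{prop:W}. The curve then has Newton polygon $\sspoly^N\oplus\ord^{g-N}$. If $\kappa=2$, then $\Phi=0$ and $X$ is constant. The curve then has $a$-number $N$ and $p$-rank $g-N$.

Each of these conditions defines a locally closed subset of $\mathcal M_g$ over $k$. We have shown that the subset is nonempty, so it has a $k$-point. \qed

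\subsection{Proof of Theorem~\ref{the:main}}
For $p>p_1(\varepsilon)$ and $g\geq g_1(\varepsilon)$, the assertion follows from Theorem~\ref{the:precise} and Lemma~\ref{lem:codim}. Finitely many primes remain. For each of them it suffices to find, in every large genus, strata whose codimension is at least a positive constant times $g^2$ and which contain the Jacobian of a smooth curve.

Let $p$ be odd. For $j\geq1$, the smooth projective curve
\[
 Y_j:\quad y^p-y=x^{p^j+1}
\]
is supersingular of genus $\gamma_j=p^j(p-1)/2$~\cite[Section~13]{GV92}. The differential $dx$ has divisor $(2\gamma_j-2)\infty$, and $x$ has a pole of order $p$ at $\infty$. Hence the differentials
\[
 d(x^i),\qquad 1\leq i\leq1+\frac{2\gamma_j-2}p,\quad p\nmid i,
\]
are regular, exact and linearly independent. There are at least $\gamma_j/(2p)$ of them.

For large $g$, let $j$ be maximal with $2\gamma_j\leq g$. Then $\gamma_j>g/(2p)$. A double cover of $Y_j$ branched at $2(g-2\gamma_j+1)$ points has genus $g$. Its Jacobian has a supersingular isogeny factor of dimension $\gamma_j$. The differentials above pull back injectively, so its $a$-number is at least $g/(4p^2)$. By Lemma~\ref{lem:codim}, both of its strata have codimension at least $g^2/(32p^4)$.

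Let $p=2$. There is a supersingular curve of every genus~\cite{GV95}, and its Newton stratum has codimension at least $g^2/4$. The curve $y^2+y=x^{2g+1}$ has genus $g$ and carries the exact regular differentials $x^i\,dx$, with $i$ even and $0\leq i<g$. Its Ekedahl--Oort stratum therefore has codimension at least $g^2/8$.

This proves Theorem~\ref{the:main}. Corollary~\ref{cor:main} is the case $\varepsilon=1$. \qed

\section{Examples}\label{Sec:7}

\subsection{The space $\mathcal W$ for $n=2$}
Take $n=2$ and $G=1$ in Proposition~\ref{prop:W}. Then $\mathcal W$ is the line of matrices
\[
 t\begin{pmatrix}\beta^2&-\beta\\-\beta&1\end{pmatrix},\qquad \beta^{p+1}=-1.
\]
The $p+1$ possible values of $\beta$ give the tangent directions of the $p+1$ branches of the supersingular locus at $E^2$. For general even $n$ and $G=1$, the space $\mathcal W$ has dimension $n^2/4$, which is the dimension of the supersingular locus of $\mathcal A_n$. Thus replacing that locus by $\mathcal W$ does not increase the number of equations.

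\subsection{The Klein four-group}
Take $q=4$ and $b=302$. The left side of \eqref{eq:ratio} is
\[
 \frac{16}5\cdot\frac{302}{322}=\frac{2416}{805}>3,
\]
and $\gamma=46357$. So, for all large $g$ and all $p>p_0(302)$, the curves in Corollary~\ref{cor:main} can be chosen to carry an action of $(\mathbb Z/2\mathbb Z)^2$.

\end{document}
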